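\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\IR}{\mathbb R}\newcommand{\IN}{\mathbb N}\newcommand{\IT}{\mathbb T}
\newcommand{\CA}{\mathcal A}\newcommand{\CD}{\mathcal D}\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}\newcommand{\CO}{\mathcal O}\newcommand{\CZ}{\mathcal Z}
\newcommand{\cstar}{\ensuremath{\mathrm C^*}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prim}{Prim}\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
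\newtheorem{example}[theorem]{Example}
\newtheorem*{defie}{Definition}
\numberwithin{equation}{section}
\renewcommand{\theequation}{e\thesection.\arabic{equation}}

\title[Automatic regularity for Lie group actions]{Automatic regularity for Lie group actions that are free on primitive ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend automatic equivariant Jiang--Su stability from discrete groups to Lie groups, for actions that are free on the primitive ideal space.
Let $\CD$ be one of $\CZ$, $\CO_\infty$, $\CO_2$.
We show that every such action of an amenable Lie group on a separable $\CD$-stable \cstar-algebra is equivariantly $\CD$-stable.
Nuclearity is not assumed, and the primitive ideal space may be non-Hausdorff and infinite-dimensional.
On $\CO_\infty$-stable algebras these actions are moreover isometrically shift-absorbing, so that flows of this kind have the Rokhlin property.
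It follows that on separable nuclear stable $\CO_2$-stable algebras, they are classified up to cocycle conjugacy by the induced action on primitive ideals.
By duality we obtain corresponding results for flows with trivial Connes spectrum on simple \cstar-algebras.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Classification theorems for group actions on \cstar-algebras require some regularity of the action, beyond regularity of the algebra.
The basic condition is the following.

\begin{defie}[see \cite{SzSSA}]
Let $\CD$ be a strongly self-absorbing \cstar-algebra.
A continuous action $\alpha:G\curvearrowright A$ is equivariantly $\CD$-stable if $\alpha$ and $\alpha\otimes\id_\CD$ are cocycle conjugate.
\end{defie}

Szab\'o conjectured in \cite{SzSI} that for countable amenable groups acting on separable simple nuclear $\CZ$-stable algebras, equivariant $\CZ$-stability comes for free.
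This is known in the traceless case \cite{SzKP}, and was recently proved in the unital stably finite case \cite{OA1}; see also \cite{Gar1}.
It has since become an ingredient in the classification of strongly outer actions \cite{Gar2}.

For non-discrete groups the verbatim statement is false.
The dual circle action on an irrational rotation algebra has a commutative fixed point algebra, so it is not equivariantly $\CZ$-stable.
Accordingly, the classification theorems of Szab\'o \cite{SzR}, Gabe--Szab\'o \cite{GS} and Pagliero--Szab\'o \cite{PS} take the Rokhlin property \cite{Kis} or isometric shift-absorption as a hypothesis.
Both ask for central sequences on which the group acts continuously in a prescribed way, and they are hard to verify.
The closest earlier results deduce equivariant regularity from finite Rokhlin dimension with commuting towers \cite{HSWW,GarC,SzRD}.
This covers, for example, flows that lie over a free flow on a finite-dimensional space.
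Those arguments need a uniform bound on the number of towers, and in infinite dimensions freeness alone gives no such bound, even for single homeomorphisms; cf.\ \cite{TTY}.

On the von Neumann algebra side, Shimada \cite{Shi} proved that a flow on an injective factor has the Rokhlin property if its Connes--Takesaki module is faithful.
Szab\'o asked in the introduction of \cite{SzR} whether a sufficiently non-trivial action on the classifying invariant forces the Rokhlin property for \cstar-algebras too.
We answer this when the invariant is the primitive ideal space, and we do so for all Lie groups.
Throughout, Lie groups are second countable and may be disconnected.

\begin{theoremi}\label{thm:A}
Let $\CD\in\{\CZ,\CO_\infty,\CO_2\}$, let $A$ be a separable $\CD$-stable \cstar-algebra, and let $G$ be an amenable Lie group.
Every action $G\curvearrowright A$ that is free on $\Prim(A)$ is equivariantly $\CD$-stable.
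In particular, $A\rtimes G$ is $\CD$-stable.
\end{theoremi}

\begin{theoremi}\label{thm:B}
Let $A$ be a separable $\CO_\infty$-stable \cstar-algebra and $G$ any Lie group.
Every action $G\curvearrowright A$ that is free on $\Prim(A)$ is isometrically shift-absorbing.
For $G=\IR^k$, it has the Rokhlin property.
\end{theoremi}

The only dynamical assumption here is visible on the invariant.
We thus get classification theorems in which no central sequences appear.

\begin{theoremi}\label{thm:C}
Let $A$ and $B$ be separable nuclear \cstar-algebras.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Suppose that $A$ and $B$ are stable and $\CO_2$-stable.
Let $\alpha$ and $\beta$ be actions of an amenable Lie group on $A$ and $B$ that are free on primitive ideals.
Then $\alpha$ and $\beta$ are cocycle conjugate if and only if there is an equivariant homeomorphism $\Prim(A)\to\Prim(B)$.
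\item Suppose that $A$ is $\CO_\infty$-stable.
Two flows on $A$ that induce the same free action on $\Prim(A)$ are cocycle conjugate via an approximately inner automorphism.
\end{enumerate}
\end{theoremi}

Duality transports these results to simple algebras.

\begin{theoremi}\label{thm:D}
Let $\alpha$ and $\beta$ be flows with trivial Connes spectrum on separable simple \cstar-algebras $A$ and $B$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For $\CD\in\{\CZ,\CO_\infty,\CO_2\}$, the flow $\alpha$ is equivariantly $\CD$-stable if and only if $A\rtimes_\alpha\IR$ is $\CD$-stable.
\item Suppose that both crossed products are nuclear and $\CO_2$-stable.
Then $\alpha\otimes\id_\CK$ and $\beta\otimes\id_\CK$ are cocycle conjugate if and only if the dual flows on $\Prim(A\rtimes_\alpha\IR)$ and $\Prim(B\rtimes_\beta\IR)$ are topologically conjugate.
\end{enumerate}
\end{theoremi}

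Two obstacles have to be overcome in the proof.
First, $\Prim(A)$ may carry no non-constant continuous functions, so there may be no towers in the center.
We instead enlarge an ideal step by step, and each step produces a commutative algebra of central sequences on which $G$ has local slices.
Second, the number of towers is uncontrolled.
We therefore combine the towers with $\ell^2$-estimates, which do not depend on their number, by making their contributions orthogonal or anticommuting.
The result is a locally equivariant family of creation operators indexed by functions on $G$, which we call a field.

The slice argument goes back to Gleason and Palais \cite{Pal}, and transporting a central copy of $\CD$ along a tower is familiar from \cite{HSWW,SzRD}.
The signs are those of the Jordan--Wigner transformation \cite{JW} and of the graded product in $K$-theory.
The case $\CD=\CZ$ ends with an appeal to the Kirchberg--R{\o}rdam character criterion, which was proposed in \cite{KR} and proved in the recent preprint \cite{OA2}.
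Theorems \ref{thm:B} and \ref{thm:C} do not depend on it.

Theorem \ref{thm:A} fails for the compact group $\IT^\IN$; see Example \ref{ex:nonLie}.
Our method also stops short of flows with full Connes spectrum on simple algebras.
In particular, we do not decide whether an outer flow on a Kirchberg algebra with purely infinite simple crossed product must have the Rokhlin property, which would be a \cstar-analog of the theorem of Houdayer--Marrakchi \cite{HM}.

\section{Preliminaries}

Throughout, $A$ is a separable \cstar-algebra, $G$ is a second countable locally compact group with a left Haar measure, and $\alpha:G\curvearrowright A$ is a continuous action.
All actions induced by $\alpha$ are again denoted by $\alpha$.
We write $\lambda$ for left translation and $\{x,y\}=xy+yx$.
Ideals are closed and two-sided.

\begin{notation}
The space $\Prim(A)$ is a Baire space, and the functions $P\mapsto\|a+P\|$ are lower semi-continuous; see \cite[Chapter 3]{Dix}.
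The action $gP=\alpha_g(P)$ is jointly continuous.
For an ideal $I$ and $X\subset G$ we put
\[
\hull(I)=\{P\in\Prim(A)\mid I\subset P\},\qquad I_X=\bigcap_{g\in X}\alpha_g(I).
\]
If $V$ is compact, then $V\cdot\hull(I)$ is closed, and hence
\begin{equation}\label{eq:hull}
\hull(I_V)=V\cdot\hull(I).
\end{equation}
If $a\in I_+$ and $\|\alpha_v(a)-a\|<\eps$, then $(a-\eps)_+\in\alpha_v(I)$.
Thus the ideals $I_V$ have dense union in $I$ as $V$ runs through the neighborhoods of the identity.
\end{notation}

\begin{notation}[cf.\ \cite{Kir,SzSSA}]
A bounded sequence $(x_n)$ in $A$ is equicontinuous if $\sup_n\|\alpha_g(x_n)-x_n\|\to0$ as $g\to1$.
Let $\CA=A_{\infty,\alpha}$ be the algebra of these sequences modulo null sequences, and set
\[
F=(\CA\cap A')/(\CA\cap A^\perp).
\]
This algebra carries a continuous $G$-action, and it is unital because $A$ has an approximately invariant approximate unit.
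For $x\in F$ and $a\in A$, the product $xa\in\CA$ is well defined.

The action $\alpha$ is \emph{isometrically shift-absorbing} \cite{GS} if there is an equivariant linear map $\mathfrak s:L^2(G)\to F$ with $\mathfrak s(\xi)^*\mathfrak s(\eta)=\langle\xi,\eta\rangle1$.
\end{notation}

\begin{theorem}\label{thm:cited}
Let $\CD$ be strongly self-absorbing.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \textup{(\cite[Corollary 3.8]{SzSSA})}
The action $\alpha$ is equivariantly $\CD$-stable if and only if there is a unital $*$-homomorphism $\CD\to F^\alpha$.
\item \textup{(\cite{OA2})}
A non-zero separable unital \cstar-algebra $E$ is $\CZ$-stable if and only if $E_\omega\cap E'$ has no characters.
\end{enumerate}
\end{theorem}

Every map $k:\IN\to\IN$ with $k(n)\to\infty$ induces a unital equivariant endomorphism $(x_n)\mapsto(x_{k(n)})$ of $F$, which we call a \emph{reindexing}.
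The next two lemmas are standard, but we need their precise form.

\begin{lemma}\label{lem:reindex}
Let $E,E'\subset F$ be separable.
Suppose we are given countably many pairs $(z,f)$ in $F$, each with an ideal $I$ such that $zI=0$ and $f$ is represented by a sequence in $I$.
Then there is a reindexing $\kappa$ with $[\kappa(E),E']=0$ and $\kappa(z)f=0$ for all these pairs.
\end{lemma}
\begin{proof}
Fix representing sequences for the pairs and for countable dense subsets of $E$ and $E'$.
For fixed $n$, the relevant norms $\|[x_k,x'_n]\|$ and $\|z_kf_n\|$ tend to zero as $k\to\infty$.
Choose $k(n)\geq n$ so that the first $n$ of them are at most $1/n$.
\end{proof}

We also use the double sequence version of $F$,
\[
\hat F=(\CA_{\infty,\alpha}\cap A')/(\CA_{\infty,\alpha}\cap A^\perp)\ \supset\ F.
\]
Every bounded equicontinuous sequence in $F$ defines an element of $\hat F$.
Indeed, the sequences that have an equicontinuous lift to $\CA\cap A'$ form a \cstar-algebra, and this algebra contains all convolutions with functions in $C_c(G)$.

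\begin{lemma}\label{lem:diagonal}
Let $E\subset\hat F$ be a separable invariant unital \cstar-subalgebra.
There is a unital equivariant $*$-homomorphism $\kappa:E\to F$ that agrees with a reindexing on $E\cap F$ and satisfies $\|\kappa(x)a\|\le\|xa\|$ for $x\in E$ and $a\in A$.
\end{lemma}
\begin{proof}
Choose a separable invariant subalgebra $E_0\subset\CA_{\infty,\alpha}$ containing $A$ and lifts of the elements of $E$, where the elements of $E\cap F$ are lifted to $\CA$.
Represent a countable dense $\mathbb Q[i]$-$*$-subalgebra of $E_0$ by double sequences $(x_{m,n})$, independent of $m$ for elements of $\CA$.
Write $x_m\in\CA$ for the class of the $m$-th row.

The algebraic relations, the norms and the action on compact subsets of $G$ are described by countably many norm estimates.
Choose $k(m)\geq m$ so that each of the first $m$ estimates holds for the elements $x_{m,k(m)}$ at most $1/m$ worse than for the $x_m$.
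By equicontinuity of the rows, this can be done uniformly on compact subsets of $G$.
Then $x\mapsto(x_{m,k(m)})_m$ extends to an equivariant $*$-homomorphism $E_0\to\CA$ fixing $A$, and it induces $\kappa$.
\end{proof}

\begin{corollary}\label{cor:characters}
If $F^\alpha$ contains a separable unital subalgebra $D$ without characters, then $\alpha$ is equivariantly $\CZ$-stable.
\end{corollary}
\begin{proof}
Let $E$ be the infinite maximal tensor power of $D$.
Repeated use of Lemma \ref{lem:reindex} gives a unital $*$-homomorphism $E\to F^\alpha$.
Since $D$ maps unitally to $E_\omega\cap E'$, the algebra $E$ is $\CZ$-stable by Theorem \ref{thm:cited}(ii).
So $E$ contains $\CZ$ unitally, and Theorem \ref{thm:cited}(i) applies.
\end{proof}

\section{Wandering ideals and central sequences}

\begin{lemma}\label{lem:wandering}
Suppose that $G$ acts freely on $\Prim(A)$.
Let $I\neq A$ be an ideal and $M\subset G\setminus\{1\}$ a compact set.
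Then there is an ideal $J\supsetneq I$ such that $C=\hull(I)\setminus\hull(J)$ satisfies $gC\cap C=\emptyset$ for all $g\in M$.
\end{lemma}
\begin{proof}
Write $N_a(P)=\|a+P\|$.
The space $\hull(I)=\Prim(A/I)$ is Baire, and a lower semi-continuous function on it is continuous on a comeager set.
As $A$ is separable, there is a point $P_0\in\hull(I)$ at which all restrictions $N_a|_{\hull(I)}$ are continuous.

For $g\in M$ we have $g^{-1}P_0\ne P_0$, so some $a\in A$ satisfies
\begin{equation}\label{eq:separate}
|N_{\alpha_g(a)}(P_0)-N_a(P_0)|>2.
\end{equation}
This is an open condition on $g$, so finitely many elements $a$ suffice for all of $M$.
These elements and their $M$-translates form a compact subset of $A$.
Choose a relatively open neighborhood $C$ of $P_0$ in $\hull(I)$ on which $|N_b-N_b(P_0)|<1$ for all $b$ in this compact set.
If $P,gP\in C$ with $g\in M$, then $N_{\alpha_g(a)}(gP)=N_a(P)$ contradicts \eqref{eq:separate}.
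Let $J$ be the ideal with hull $\hull(I)\setminus C$.
\end{proof}

Averaging many quasicentral approximate units makes their translates commute.

\begin{lemma}\label{lem:cutoff}
Let $I$ be an ideal, $V$ a compact symmetric neighborhood of $1$, and $\mathcal S$ a countable set of bounded sequences in $A$.
There is an equicontinuous central sequence $(f_n)$ of positive contractions in $I$ such that for all $g\in G$ and $(d_n)\in\mathcal S$,
\[
[\alpha_g(f_n),f_n]\to0,\qquad[\alpha_g(f_n),d_n]\to0,
\]
and such that $f_nd_n-d_n\to0$ whenever $(d_n)\in\mathcal S$ lies in $I_V$.
\end{lemma}
\begin{proof}
Choose a compact symmetric neighborhood $W$ with $W^2\subset V$, and a continuous probability density $k$ supported in $W$.
Let $(e_i)$ be an approximate unit of $I_W$ that is quasicentral in $A$, and set $e_i'=\int k(w)\alpha_w(e_i)\,dw$.
For $w\in W$ we have $I_V\subset\alpha_w(I_W)\subset I$.
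Hence $(e'_i)$ is a central sequence in $I$ that acts as an approximate unit on $I_V$, and
\[
\|\alpha_g(e_i')-e_i'\|\le\|\lambda_gk-k\|_1.
\]

Let $L_n$ be compact symmetric sets whose interiors increase to $G$.
Given $n$, choose successively $n$ far-out terms of $(e_i')$, each commuting up to $1/n$ with the $L_n$-translates of those chosen before.
Let $f_n$ be their average.
Then $\|[\alpha_g(f_n),f_n]\|\le3/n$ for $g\in L_n$.
The remaining conditions hold if all the terms are chosen far enough out.
\end{proof}

\begin{proposition}\label{prop:model}
Suppose that $G$ is a Lie group acting freely on $\Prim(A)$.
Let $L\subset G$ be compact and $I\ne A$ an ideal.
Then there is an ideal $J\supsetneq I$ with the following property.
For every sufficiently small compact symmetric neighborhood $V$ of $1$, there are positive contractions $f_1,f_2\in F$ and a neighborhood $W$ of $1$ such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
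\item the translates of $f_1$ and $f_2$ generate a commutative \cstar-algebra $C_0(Y)$;
\item $f_1a=a$ for all $a\in J_{V^2}$, and $f_2$ is represented by a sequence in $I_W$;
\item no point of $Y$ at which $c=f_1(1-f_2)$ is non-zero is fixed by an element of $L\setminus\{1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $L$ is a neighborhood of $1$.
As $G$ is a Lie group, there is an open symmetric neighborhood $O$ with $O^2\subset L$ that contains no non-trivial subgroup.
Choose a compact neighborhood $V_0$ so small that $M=V_0(L\setminus O)V_0$ does not contain $1$.
Let $J$ and $C$ be given by Lemma \ref{lem:wandering}, and let $V\subset V_0$.

By \eqref{eq:hull} we have $\hull(I_V)\setminus\hull(J_V)\subset VC$.
For $g\in L\setminus O$, the sets $VC$ and $gVC$ are disjoint.
Comparing hulls, we obtain
\begin{equation}\label{eq:overlap}
J_V\cap\alpha_g(J_V)\subset I_V+\alpha_g(I_V).
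\end{equation}

Apply Lemma \ref{lem:cutoff} to $J_V$ and $V$.
This gives a sequence $(f_{1,n})$ in $J_V$ that acts as a unit on $J_{V^2}$.
For each $g$ in a countable dense subset of $L\setminus O$, use \eqref{eq:overlap} to write
\[
f_{1,n}\alpha_g(f_{1,n})=d_n+\alpha_g(d_n')
\]
with bounded sequences $(d_n),(d_n')$ in $I_V$.
Choose a compact symmetric neighborhood $W$ with $W^2\subset V$.
Apply Lemma \ref{lem:cutoff} to $I_W$ and $W$, with $\mathcal S$ consisting of $(f_{1,n})$ and all these sequences.
The result represents an element $f_2$ satisfying (i) and (ii).

Asymptotically, $1-f_{2,n}$ annihilates $d_n$, and $1-\alpha_g(f_{2,n})$ annihilates $\alpha_g(d_n')$.
These two factors commute asymptotically, so $c\,\alpha_g(c)=0$.
By continuity this holds for all $g\in L\setminus O$.
If $c(y)\ne0$, then the stabilizer $H$ of $y$ therefore satisfies $H\cap L\subset O$.
Since $O^2\subset L$, the set $H\cap O$ is a subgroup, so it is trivial.
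\end{proof}

\section{Slices and towers}

In this section $G$ is a Lie group and $Y$ is a second countable locally compact Hausdorff $G$-space, with $\alpha_g(f)(y)=f(g^{-1}y)$.
We fix an open, symmetric, relatively compact neighborhood $K$ of $1$.

\begin{definition}
Let $L\subset G$ be an open neighborhood of $1$.
An \emph{$L$-slice} is a locally compact subset $S\subset Y$ such that $L\times S\to Y$, $(g,s)\mapsto gs$, is an open embedding.
A \emph{tower} is a pair $(S,\rho)$ consisting of a $K^4$-slice and a function $\rho\in C_c(S)_+$.
For $\zeta\in C_c(K)$, we denote by $\zeta\times\rho\in C_c(Y)$ the function $gs\mapsto\zeta(g)\rho(s)$, extended by zero outside $K^4S$.
\end{definition}

\begin{lemma}[cf.\ \cite{Pal}]\label{lem:slice}
Let $L$ be an open, symmetric, relatively compact neighborhood of $1$.
If $y_0\in Y$ is not fixed by any element of $\overline{L^2}\setminus\{1\}$, then $y_0$ lies in an $L$-slice.
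\end{lemma}
\begin{proof}
Let $\mathcal V$ be the span of the real functions $\int k(g)\alpha_g(f)\,dg$ with $k\in C_c^\infty(G)$ and $f\in C_c(Y)$.
It is translation invariant and separates points.
For $f\in\mathcal V$, the function $f(gy)$ is smooth in $g$, with derivatives jointly continuous in $(g,y)$.

Suppose that $X$ in the Lie algebra satisfies $\frac{d}{dt}|_{t=0}f(\exp(tX)y_0)=0$ for all $f\in\mathcal V$.
By invariance of $\mathcal V$ the derivative vanishes for all $t$, so $\exp(\IR X)$ fixes $y_0$ and $X=0$.
Hence there is a tuple $f\in\mathcal V^{\dim G}$ such that $g\mapsto f(gy_0)$ has invertible differential at $1$.
The implicit function theorem with parameters gives open neighborhoods $O\ni1$ and $Y_0\ni y_0$ and a continuous map $h:Y_0\to O$ such that $h(y)$ is the unique solution $g\in O$ of $f(gy)=f(y_0)$.

Put $S_0=h^{-1}(1)$.
Any $y$ near $s\in S_0$ can be written as $h(y)^{-1}\cdot h(y)y$, with $h(y)$ near $1$ and $h(y)y\in S_0$ near $s$.
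So the map $G\times S_0\to Y$ is open.
It is injective on $L\times S$ for some open neighborhood $S$ of $y_0$ in $S_0$.
Otherwise there would be $g_n\in L^2\setminus\{1\}$ and $s_n,s_n'\to y_0$ in $S_0$ with $g_ns_n=s_n'$.
Every cluster point of $(g_n)$ fixes $y_0$, so $g_n\to1$.
Then $g_n=h(s_n)=1$ for large $n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:riemann}
Let $c\in C_0(Y)_+$, and suppose that no point with $c(y)>0$ is fixed by an element of $\overline{K^{10}}\setminus\{1\}$.
For every finite set $Z\subset C_c(K)$ and $\eps>0$, there are towers $(S_1,\rho_1),\dots,(S_m,\rho_m)$ with
\[
\Big\|\sum_{j=1}^m\zeta\times\rho_j-\int\zeta(g)\alpha_g(c)\,dg\Big\|\le\eps,\qquad\zeta\in Z.
\]
\end{lemma}
\begin{proof}
Replace $c$ by $(c-\delta)_+$ for small $\delta$.
By Lemma \ref{lem:slice} and a finite partition of unity, we may then assume that $c\in C_c(KS)$ for a $K^5$-slice $S$.
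For $k\in K$, the set $k^{-1}S$ is a $K^4$-slice.
Let $\rho_k$ be the restriction of $c$ to it.
We claim that
\begin{equation}\label{eq:fubini}
\int_K\zeta\times\rho_k\,dk=\int\zeta(g)\alpha_g(c)\,dg.
\end{equation}
Both sides vanish outside $K^2S$.
At a point $hs$ with $h\in K^2$ and $s\in S$, the left side is $\int_K\zeta(hk)c(k^{-1}s)\,dk$.
The right side is the same integral taken over $G$, by left invariance.
If the integrand is non-zero at $k$, then $k\in K^3$ and $k^{-1}s\in KS$, which forces $k\in K$.
This proves \eqref{eq:fubini}.

The integrand on the left of \eqref{eq:fubini} is norm-continuous in $k$ and compactly supported in $K$.
A sufficiently fine Riemann sum, with its coefficients absorbed into the $\rho_k$, gives the towers.
\end{proof}

We now transport central copies of $\CD$ along the towers.
These copies need not be equicontinuous, but their transports are.

\begin{lemma}\label{lem:transport}
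Suppose that $A$ is $\CD$-stable for a strongly self-absorbing $\CD$, and that $C_0(Y)\subset F$ equivariantly.
Let $S_1,\dots,S_m$ be $K^4$-slices and $U_j=K^4S_j$.
There are a reindexing $\kappa$ and $*$-homomorphisms $\tau_j:C_0(U_j)\otimes\CD\to F$ such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\tau_j(\phi\otimes1)=\kappa(\phi)$ for $\phi\in C_0(U_j)$;
\item if $\phi$ is supported in $XS_j$, where $X$ and $gX$ are compact subsets of $K^4$, then $\alpha_g(\tau_j(\phi\otimes d))=\tau_j(\alpha_g(\phi)\otimes d)$;
\item the invariant \cstar-algebras $E_j$ generated by the ranges of the $\tau_j$ commute with each other and with $\kappa(C_0(Y))$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $A\cong A\otimes\CD^{\otimes\infty}$, there are c.p.c.\ maps $w_n:\CD\to A$ such that
\[
[w_n(d),a]\to0,\quad w_n(1)a\to a,\quad\big(w_n(dd')-w_n(d)w_n(d')\big)a\to0
\]
for all $a\in A$ and $d,d'\in\CD$.
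This convergence is uniform for $a$ in compact sets.
Pass successively to sparser subsequences $w^1_n,\dots,w_n^m$, so that $[\alpha_g(w^i_n(d)),w^j_n(d')]\to0$ for $i\ne j$, uniformly for $g$ in compact sets.

For $\phi\in C_0(U_j)$ and $d\in\CD$, define $z_n^j(\phi\otimes d)\in C_0(Y,A)$ by
\[
z^j_n(\phi\otimes d)(gs)=\phi(gs)\,\alpha_g(w^j_n(d)),\qquad g\in K^4,\ s\in S_j,
\]
and by zero outside $U_j$.
With respect to the diagonal action, the identity in (ii) holds exactly for each $z^j_n$.
In particular, the sequences $(z_n^j(\phi\otimes d))_n$ are equicontinuous.

Let $\Theta:C_0(Y)\otimes A\to\CA$ be the equivariant $*$-homomorphism $\phi\otimes a\mapsto\phi a$.
Since $K^4$ is relatively compact, the sequences $(\Theta\circ z^j_n)_n$ define $*$-homomorphisms $C_0(U_j)\otimes\CD\to\hat F$.
They satisfy (i)--(iii) with the identity in place of $\kappa$.
Now apply Lemma \ref{lem:diagonal}.
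\end{proof}

\section{Fields}

We keep the Lie group $G$ and the neighborhood $K$.
From now on $\CD\in\{\CZ,\CO_\infty,\CO_2\}$ and $A$ is $\CD$-stable.
If $\CD=\CO_2$, we assume in this section that $\alpha$ is equivariantly $\CO_\infty$-stable.
That assumption will be removed in the last section.

Call a linear map $x:C_c(K)\to F$ \emph{covariant} if $\alpha_g(x(\xi))=x(\lambda_g\xi)$ whenever both $\xi$ and $\lambda_g\xi$ belong to $C_c(K)$.

\begin{definition}\label{def:field}
A \emph{field} $x$ with \emph{intensity} $\mu$ consists of a positive linear map $\mu:C_c(K)\to F$, bounded for the supremum norm, together with the following data.
\begin{itemize}[leftmargin=*]
\item For $\CD=\CZ$: covariant maps $x_1,\dots,x_4$ and positive linear maps $\mu_1,\dots,\mu_4$ with sum $\mu$, such that
\[
\{x_l(\xi),x_l(\eta)\}=0,\qquad\{x_l(\xi)^*,x_l(\eta)\}=\mu_l(\bar\xi\eta).
\]
\item For $\CD=\CO_\infty$: covariant maps $x_1,x_2,\dots$ such that
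\[
x_k(\xi)^*x_l(\eta)=\delta_{k,l}\,\mu(\bar\xi\eta).
\]
\item For $\CD=\CO_2$: a covariant map $x$ and an isometry $s\in F^\alpha$ such that, with $\Gamma=2ss^*-1$,
\[
x(\xi)^*=x(\bar\xi),\qquad\{x(\xi),x(\eta)\}=2\mu(\xi\eta),\qquad\{\Gamma,x(\xi)\}=0.
\]
\end{itemize}
We say that a field commutes with a subset of $F$ if the \cstar-algebra generated by these data does.
\end{definition}

In all cases, each of the covariant maps satisfies
\begin{equation}\label{eq:norm}
\|x(\xi)\|^2\le2\|\mu(|\xi|^2)\|.
\end{equation}

\begin{notation}[twisting]
Let $b\in F$ be an element whose translates commute with a field $x$, and let $E_0=\cstar(\alpha_g(b)\mid g\in K)$.
Unless $\CD=\CO_\infty$, assume that $E_0$ is commutative.
Extend $x$ and $\mu$ to $C_c(K)\odot E_0$ by $x(\xi\otimes e)=x(\xi)e$ and $\mu(\zeta\otimes e)=\mu(\zeta)e$, and likewise for $x_l$ and $\mu_l$.

The relations in Definition \ref{def:field} persist for these $E_0$-valued functions.
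The extension of $\mu$ is bounded, as it is the product of a bounded completely positive map with a commuting $*$-homomorphism.
By \eqref{eq:norm}, all the maps therefore extend continuously to $C_0(K,E_0)$.
Let $x^b(\xi)$ be the value of $x$ on the function $g\mapsto\xi(g)\alpha_g(b)$, and define $x_l^b$, $\mu^b$ and $\mu_l^b$ in the same way.
Explicitly,
\begin{equation}\label{eq:twist}
x^b(\xi)=\lim\sum_ix(\xi\phi_i)\alpha_{g_i}(b),
\end{equation}
where $(\phi_i)$ runs through finer and finer finite partitions of unity on $\supp\xi$, and $g_i\in\supp\phi_i\cap\supp\xi$.
This formula shows that $x^b$ is covariant.
In particular, if $b\geq0$, then $x^b$ is a field with intensity $\mu^{b^2}$.
\end{notation}

The next lemma adds one tower to a field, at no cost other than its intensity.

\begin{lemma}\label{lem:addition}
Let $(S,\rho)$ be a tower, and let $\tau$, $\kappa$ and $E_\tau$ be the map, the reindexing and the invariant algebra belonging to $S$ in Lemma \ref{lem:transport}.
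Let $x$ be a field with intensity $\mu$ that commutes with $E_\tau$.
Let $E'\subset F$ be a separable invariant subalgebra that commutes with $x$ and $E_\tau$.
Then there is a field that commutes with $E'$ and has intensity
\[
\zeta\mapsto\mu(\zeta)+\kappa(\zeta\times\rho).
\]
\end{lemma}
\begin{proof}
Choose $\psi\in C_c(K^3S)$ with $0\le\psi\le1$ and $\psi=1$ on $K^2\cdot\supp\rho$.
For $g\in K$ and $d\in\CD$ we have
\begin{equation}\label{eq:psi}
\alpha_g(\tau(\psi\otimes d))=\tau(\alpha_g(\psi)\otimes d),\qquad\alpha_g(\psi)=1\ \text{ on }K\cdot\supp\rho,
\end{equation}
and the first identity also holds for $\psi^{1/2}$.
For $d\in\CD$, define the covariant map
\[
t_d(\xi)=\tau\big((\xi\times\rho^{1/2})\otimes d\big).
\]

\emph{The case $\CD=\CZ$.}
There are $a_1,\dots,a_4\in\CZ$ and positive $n_1,\dots,n_4\in\CZ$ with
\[
n_la_l=a_l,\qquad a_ln_l=0,\qquad\sum_{l=1}^4\{a_l^*,a_l\}=1.
\]
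To see this, work in the dimension drop algebra $Z_{2,3}\subset\CZ$, whose fibre at $0$ is $M_2\otimes1$ and whose fibre at $1$ is $1\otimes M_3$.
Let $h:[0,1]\to[0,1]$ be continuous, equal to $1$ near $0$ and to $0$ near $1$.
Take $a_1=h^{1/2}(e_{12}\otimes1)$, and let $a_2,a_3,a_4$ be $(\frac{1-h}2)^{1/2}$ times $1\otimes e_{12}$, $1\otimes e_{23}$, $1\otimes e_{31}$.
For $n_l$ take the range projection of the respective matrix unit, multiplied by a function that equals $1$ on the support of $a_l$ and vanishes at the opposite endpoint.

Set $u_l=\exp(i\pi\,\tau(\psi\otimes n_l))$.
By \eqref{eq:psi}, the unitaries $\alpha_g(u_l)$ for $g\in K$ commute with each other, and
\[
\alpha_g(u_l)\,t_{a_l}(\xi)=-t_{a_l}(\xi),\qquad t_{a_l}(\xi)\,\alpha_g(u_l)=t_{a_l}(\xi).
\]
So they anticommute with $t_{a_l}(\xi)$, and hence with its adjoint.
By \eqref{eq:twist}, the same is true of $x_l^{u_l}(\eta)$.
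As $a_l^2=0$, it follows that the maps
\[
x_l'=t_{a_l}+x_l^{u_l}
\]
form a field, with $\mu_l'(\zeta)=\mu_l(\zeta)+\tau((\zeta\times\rho)\otimes\{a_l^*,a_l\})$.
Summing over $l$ gives the required intensity.

\emph{The case $\CD=\CO_\infty$.}
Let $s_0,s_1,\dots\in\CO_\infty$ be isometries with orthogonal ranges.
Put $b=\tau(\psi^{1/2}\otimes s_0)$ and $b'=(1-\kappa(\psi))^{1/2}$, so that $b^*b+b'^*b'=1$.
By \eqref{eq:psi},
\[
t_{s_l}(\xi)^*\alpha_g(b)=0=t_{s_l}(\xi)^*\alpha_g(b'),\qquad l\geq1,\ g\in K.
\]
Hence all cross terms vanish for the maps
\[
x_l'=t_{s_l}+x_{2l}^b+x_{2l+1}^{b'}.
\]
They form a field whose intensity at $\zeta$ is $\kappa(\zeta\times\rho)+\mu^{b^*b}(\zeta)+\mu^{b'^*b'}(\zeta)$, as required.

\emph{The case $\CD=\CO_2$.}
By Theorem \ref{thm:cited}(i) and Lemma \ref{lem:reindex}, there is a unital copy of $\CO_\infty$ in $F^\alpha$ that commutes with $x$, $E_\tau$ and $E'$.
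Let $r$ be one of its generating isometries, and put $p=rr^*$ and $\Gamma_1=2p-1$.
Any two non-zero projections in $\CO_2\otimes\CO_\infty\cong\CO_2$ are equivalent.
So this algebra contains a self-adjoint unitary $u$ that anticommutes with $1\otimes\Gamma_1$.
Multiplying $\tau$ with the inclusion of $\CO_\infty$ gives a $*$-homomorphism $\tilde\tau$ on $C_0(K^4S)\otimes\CO_2\otimes\CO_\infty$.
Set
\[
x'(\xi)=\tilde\tau\big((\xi\times\rho^{1/2})\otimes u\big)+\Gamma_1x(\xi).
\]
This map is covariant and $*$-preserving.
Its two summands anticommute, so $\{x'(\xi),x'(\eta)\}=2\kappa(\xi\eta\times\rho)+2\mu(\xi\eta)$.
Both summands anticommute with $\Gamma_1\Gamma$.
Finally, with $e=ss^*$, the element
\[
s'=(1-e)(1-p)+s(1-e)p+sre
\]
is an invariant isometry with range projection $(1-e)(1-p)+ep$.
Thus $2s's'^*-1=\Gamma_1\Gamma$, and $(x',s')$ is a field.

In each case the new field is built from elements that commute with $E'$.
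\end{proof}

\begin{definition}
An ideal $I\subset A$ is \emph{good} if there is a field whose intensity satisfies
\[
\|\mu(\zeta)\|\le\textstyle\int\zeta\qquad\text{and}\qquad\mu(\zeta)a=(\int\zeta)\,a
\]
for all $\zeta\in C_c(K)_+$ and $a\in I_{\supp\zeta}$.
\end{definition}

The ideal $I$ need not be invariant.
The zero ideal is good, by the zero field.

\begin{lemma}\label{lem:limit}
Let $J$ be an ideal.
Suppose that for every finite set $Z\subset C_c(K)_+$, all finite sets $\CF_\zeta\subset J_{\supp\zeta}$ and every $\eps>0$, there is a field with
\[
\|\mu(\zeta)\|\le\textstyle\int\zeta+\eps,\qquad\|\mu(\zeta)a-(\int\zeta)a\|\le\eps,\qquad\zeta\in Z,\ a\in\CF_\zeta.
\]
Then $J$ is good.
Consequently, the closed union of a chain of good ideals is good.
\end{lemma}
\begin{proof}
Choose a countable set $Z_0\subset C_c(K)_+$ such that every $\zeta\in C_c(K)_+$ lies between elements $\zeta'\le\zeta\le\zeta''$ of $Z_0$ with $\int(\zeta''-\zeta')$ arbitrarily small.
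Take fields $x^{(n)}$ for $\eps=1/n$ and for finite sets exhausting $Z_0$ and countable dense subsets of the ideals $J_{\supp\zeta}$, $\zeta\in Z_0$.
By monotonicity, their intensities satisfy $\limsup_n\|\mu^{(n)}(\zeta)\|\le\int\zeta$ for all $\zeta\geq0$.
Applying this to $\zeta-\zeta'$ shows that $\mu^{(n)}(\zeta)a\to(\int\zeta)a$ for all $\zeta\geq0$ and $a\in J_{\supp\zeta}$.

By \eqref{eq:norm}, the maps $x^{(n)}$ are uniformly bounded on the functions supported in any fixed compact subset of $K$.
Covariance then shows that the sequences $(x^{(n)}(\xi))_n$ are equicontinuous.
They define a field with values in $\hat F$, and Lemma \ref{lem:diagonal} turns it into the desired field in $F$.

Now let $J$ be the closed union of a chain of good ideals, and let $a\in J_{\supp\zeta}$ be positive.
The elements $\alpha_g^{-1}(a)$ for $g\in\supp\zeta$ form a compact subset of $J$.
Given $\delta>0$, they all have distance less than $\delta$ from a single member $I$ of the chain, and then $(a-\delta)_+\in I_{\supp\zeta}$.
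So the first part applies to $J$.
\end{proof}

\begin{theorem}\label{thm:field}
Suppose that $G$ acts freely on $\Prim(A)$.
Then there is a field with intensity $\mu(\zeta)=(\int\zeta)\,1$.
\end{theorem}
\begin{proof}
We have to show that $A$ is good.
By Lemma \ref{lem:limit} and Zorn's lemma, there is a maximal good ideal $I$.
Suppose that $I\neq A$, and let $J\supsetneq I$ be given by Proposition \ref{prop:model} for $L=\overline{K^{10}}$.
We verify the hypothesis of Lemma \ref{lem:limit} for $J$, which will contradict maximality.
Let $Z$, $\CF_\zeta$ and $\eps$ be given.

The elements $\alpha_g^{-1}(a)$ with $\zeta\in Z$, $a\in\CF_\zeta$ and $g\in\supp\zeta$ form a compact subset of $J$.
Choose $V$ so small that Proposition \ref{prop:model} applies, and that all these elements have distance at most $\delta$ from $J_{V^2}$, where $\delta\int\zeta\le\eps/2$ for $\zeta\in Z$.
We obtain $f_1$, $f_2$, $W$, $Y$ and $c=f_1-f_1f_2$.

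By Lemma \ref{lem:riemann}, there are towers $(S_j,\rho_j)$, $1\le j\le m$, with
\begin{equation}\label{eq:towers}
\Big\|\sum_j\zeta\times\rho_j-\int\zeta(g)\alpha_g(c)\,dg\Big\|\le\eps',\qquad\zeta\in Z,
\end{equation}
where $\eps'\le\eps$ and $\eps'\|a\|\le\eps/2$ for all $a\in\bigcup_\zeta\CF_\zeta$.
Lemma \ref{lem:transport} provides $\kappa$, $\tau_j$ and $E_j$.
Write $f_i'=\kappa(f_i)$.
Since $\kappa$ is a reindexing, $f_1'$ still acts as a unit on $J_{V^2}$, and $f_2'$ is still represented by a sequence in $I_W$.

Let $x$ be a field witnessing that $I$ is good, with intensity $\mu$.
If $\zeta\geq0$ and $\supp\zeta\subset gW$, then $\alpha_g(f_2')$ is represented by a sequence in $I_{gW}\subset I_{\supp\zeta}$.
By Lemma \ref{lem:reindex}, we may replace $x$ by a reindexed copy that commutes with $\kappa(C_0(Y))$ and all $E_j$, and that satisfies
\begin{equation}\label{eq:relative}
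\mu(\zeta)\,\alpha_g(f_2')=\big(\textstyle\int\zeta\big)\,\alpha_g(f_2')\qquad\text{whenever }\zeta\ge0,\ \supp\zeta\subset gW.
\end{equation}
Here it suffices to treat a countable dense set of pairs $(\zeta,g)$, as both sides are continuous.

Put $b=(f_1'f_2')^{1/2}$.
The twisted field $x^b$ commutes with all $E_j$.
By \eqref{eq:twist} and \eqref{eq:relative}, its intensity is
\[
\mu^{b^2}(\zeta)=\lim\sum_i\mu(\zeta\phi_i)\,\alpha_{g_i}(f_1'f_2')=\int\zeta(g)\alpha_g(f_1'f_2')\,dg.
\]
Now add the towers $m,m-1,\dots,1$ one at a time by Lemma \ref{lem:addition}.
When adding tower $j$, take $E'=\cstar(E_1,\dots,E_{j-1})$.
By \eqref{eq:towers}, the intensity $\mu'$ of the resulting field satisfies
\[
\Big\|\mu'(\zeta)-\int\zeta(g)\alpha_g(f_1')\,dg\Big\|\le\eps',\qquad\zeta\in Z.
\]
In particular $\|\mu'(\zeta)\|\le\int\zeta+\eps$.
For $a\in\CF_\zeta$ and $g\in\supp\zeta$, the choice of $V$ gives $\|\alpha_g(f_1')a-a\|\le\delta$.
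Therefore $\|\mu'(\zeta)a-(\int\zeta)a\|\le\eps$, as required.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $K_n$ be open, symmetric, relatively compact neighborhoods of $1$ that increase to $G$.
Let $x^{(n)}$ be the field from Theorem \ref{thm:field} for $K_n$ and $\CD=\CO_\infty$.
For $\xi\in C_c(G)$, the elements $x_1^{(n)}(\xi)$ are defined for large $n$, and they have norm $\|\xi\|_2$.
By covariance they form an equicontinuous sequence, and so they define $\mathfrak s(\xi)\in\hat F$.
The map $\mathfrak s$ is linear and equivariant, with $\mathfrak s(\xi)^*\mathfrak s(\eta)=\langle\xi,\eta\rangle1$.
Extend it to $L^2(G)$ and apply Lemma \ref{lem:diagonal}.

For actions of $\IR^k$ on separable $\CO_\infty$-stable algebras, isometric shift-absorption is equivalent to the Rokhlin property by \cite{GS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
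We treat $\CO_\infty$ before $\CO_2$.
As $\CO_2$-stable algebras are $\CO_\infty$-stable, the extra assumption of Section 4 is then satisfied.

Let $L_n$ be compact sets whose interiors increase to $G$.
By amenability, there are real functions $\xi_n\in C_c(G)$ with $\|\xi_n\|_2=1$ and $\|\lambda_g\xi_n-\xi_n\|_2\le1/n$ for $g\in L_n$.
Choose $K_n$ containing $\supp\xi_n$ and $L_n\cdot\supp\xi_n$, and let $x^{(n)}$ be the field from Theorem \ref{thm:field} for $K_n$.
By covariance and \eqref{eq:norm}, each of its maps satisfies
\[
\|\alpha_g(x^{(n)}(\xi_n))-x^{(n)}(\xi_n)\|\le\sqrt2/n,\qquad g\in L_n.
\]
So these sequences define invariant elements of $\hat F$.
Lemma \ref{lem:diagonal} yields the following elements of $F^\alpha$.

For $\CD=\CO_\infty$, we get a sequence of isometries with orthogonal ranges.
For $\CD=\CO_2$, we get an isometry $s$ and a self-adjoint unitary $z$ that anticommutes with $2ss^*-1$.
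Then $zss^*z=1-ss^*$, so $s$ and $zs$ generate a unital copy of $\CO_2$.
In both cases Theorem \ref{thm:cited}(i) applies.

For $\CD=\CZ$, we get $z_1,\dots,z_4$ with $z_l^2=0$ and $\sum_l\{z_l^*,z_l\}=1$.
A character would vanish on every $z_l$, so these elements generate a unital \cstar-algebra without characters.
Corollary \ref{cor:characters} applies.

Finally, cocycle conjugate actions have isomorphic crossed products, so $A\rtimes G\cong(A\rtimes G)\otimes\CD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
(i): Pagliero--Szab\'o \cite{PS} prove that amenable, isometrically shift-absorbing, equivariantly $\CO_2$-stable actions on separable nuclear stable algebras are cocycle conjugate precisely when their actions on primitive ideals are conjugate.
Amenability follows from that of the group, and the other two hypotheses hold by Theorems \ref{thm:A} and \ref{thm:B}.

(ii): Both flows have the Rokhlin property by Theorem \ref{thm:B}.
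By \cite[Theorem B]{SzR}, two Rokhlin flows on a separable nuclear $\CO_\infty$-stable algebra that induce the same action on primitive ideals are cocycle conjugate via an approximately inner automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $C=A\rtimes_\alpha\IR$.
The Connes spectrum of $\alpha$ consists of those $q$ with $I\cap\hat\alpha_q(I)\ne0$ for every non-zero ideal $I\subset C$; see \cite[Section 8.11]{Ped}.
We claim that $\hat\alpha$ is free on $\Prim(C)$.

Suppose that $\hat\alpha_q(P)=P$, and let $I\neq0$ be an ideal.
Since $A$ is simple, $C$ has no non-trivial $\hat\alpha$-invariant ideals.
So some translate $P'$ of $P$ does not contain $I$.
As $\hat\alpha_q(P')=P'$, it does not contain $\hat\alpha_q(I)$ either.
Since $P'$ is prime, we get $I\cap\hat\alpha_q(I)\neq0$.
Hence $q$ lies in the Connes spectrum, and $q=0$.

(i): If $C$ is $\CD$-stable, then $\hat\alpha$ is equivariantly $\CD$-stable by Theorem \ref{thm:A}, and hence so is its dual flow.
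By Takai duality, the latter is cocycle conjugate to $\alpha\otimes\id_\CK$.
Equivariant $\CD$-stability is invariant under equivariant Morita equivalence \cite{BS}, so it passes to $\alpha$.
The converse is clear.

(ii): Suppose that the dual flows on the primitive ideal spaces are conjugate.
By Theorem \ref{thm:C}(i), the flows $\hat\alpha\otimes\id_\CK$ and $\hat\beta\otimes\id_\CK$ are cocycle conjugate.
Their duals are then conjugate, and Takai duality gives the claim.
Conversely, a cocycle conjugacy induces a conjugacy of the dual flows.
\end{proof}

We close by showing that Theorem \ref{thm:A} does not extend to all compact groups.
The obstruction is an Euler class of the kind used in \cite{HRW}.

\begin{example}\label{ex:nonLie}
Let $d_k=2^k$ and
\[
A=\bigotimes_{k\geq1}\big(C(S^{2d_k+1})\otimes M_2\big).
\]
Let the $k$-th circle in $G=\IT^\IN$ act on the $k$-th factor, by scalar multiplication on the sphere and by $\operatorname{Ad}\operatorname{diag}(1,z)$ on $M_2$.
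Then $A$ is $\CZ$-stable, and $G$ acts freely on $\Prim(A)=\prod_kS^{2d_k+1}$.
The fixed point algebra is
\[
A^G=\bigotimes_{k\geq1}\operatorname{End}(1\oplus\ell_k),
\]
where $\ell_k$ is a line bundle over $\mathbb{CP}^{d_k}$ whose Chern class $c_k$ generates the cohomology ring.

Suppose that the action is equivariantly $\CZ$-stable.
Then the corner $A^G$ of $A\rtimes G$ is $\CZ$-stable, so its Murray--von Neumann semigroup is almost unperforated \cite{Ror}.
For large $n$, the trivial bundle of rank $n+1$ over $\mathbb{CP}^{d_1}$ embeds into $\ell_1^{\oplus2n}$, for dimension reasons.
Hence the projection onto the summand $1$ in the first factor is subequivalent in $A^G$ to two copies of the projection onto $\ell_1$.

This subequivalence already holds at some finite stage $m$.
It gives a nowhere vanishing section of $\ell_1^{\oplus2}\otimes\bigotimes_{k=2}^m(1\oplus\ell_k)$.
However, the Euler class of this bundle is
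\[
\prod_{T\subset\{2,\dots,m\}}\Big(c_1+\sum_{k\in T}c_k\Big)^2.
\]
This polynomial has non-negative coefficients and contains the monomial $c_1^2\prod_{k=2}^mc_k^{2^{k-1}}$, which is non-zero in cohomology.
This is a contradiction.
\end{example}

\begin{thebibliography}{99}

\bibitem{BS} S.~Barlak, G.~Szab\'o, \emph{Sequentially split $*$-homomorphisms between \cstar-algebras}, Internat. J. Math. 27 (2016).

\bibitem{Dix} J.~Dixmier, \emph{\cstar-algebras}, North-Holland, 1977.

\bibitem{GS} J.~Gabe, G.~Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math. 232 (2024).

\bibitem{GarC} E.~Gardella, \emph{Regularity properties and Rokhlin dimension for compact group actions}, Houston J. Math. 43 (2017).

\bibitem{Gar1} E.~Gardella, \emph{Equivariant $\CZ$-stability for amenable actions}, arXiv:2611.00995.

\bibitem{Gar2} E.~Gardella, \emph{A classification theorem for amenable, strongly outer actions}, arXiv:2612.11494.

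\bibitem{HRW} I.~Hirshberg, M.~R{\o}rdam, W.~Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing \cstar-algebras}, Math. Ann. 339 (2007).

\bibitem{HSWW} I.~Hirshberg, G.~Szab\'o, W.~Winter, J.~Wu, \emph{Rokhlin dimension for flows}, Comm. Math. Phys. 353 (2017).

\bibitem{HM} C.~Houdayer, A.~Marrakchi, \emph{The classification of flows on $\mathrm{II}_1$ factors and Connes' bicentralizer problem}, arXiv:2609.11462.

\bibitem{JW} P.~Jordan, E.~Wigner, \emph{\"Uber das Paulische \"Aquivalenzverbot}, Z. Phys. 47 (1928).

\bibitem{Kir} E.~Kirchberg, \emph{Central sequences in \cstar-algebras and strongly purely infinite algebras}, Abel Symp. 1, Springer, 2006.

\bibitem{KR} E.~Kirchberg, M.~R{\o}rdam, \emph{When central sequence \cstar-algebras have characters}, Internat. J. Math. 26 (2015).

\bibitem{Kis} A.~Kishimoto, \emph{A Rohlin property for one-parameter automorphism groups}, Comm. Math. Phys. 179 (1996).

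\bibitem{OA1} OpenAI, \emph{Equivariant Jiang--Su stability for amenable actions in the unital stably finite case}, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{The Kirchberg--R{\o}rdam character criterion}, preprint (2026), github.com/openai/math.

\bibitem{PS} M.~Pagliero, G.~Szab\'o, \emph{Classification of equivariantly $\CO_2$-stable amenable actions on nuclear \cstar-algebras}, J. Funct. Anal. 288 (2025).

\bibitem{Pal} R.~S.~Palais, \emph{On the existence of slices for actions of non-compact Lie groups}, Ann. of Math. 73 (1961).

\bibitem{Ped} G.~K.~Pedersen, \emph{\cstar-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{Ror} M.~R{\o}rdam, \emph{The stable and the real rank of $\CZ$-absorbing \cstar-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Shi} K.~Shimada, \emph{A classification of flows on AFD factors with faithful Connes--Takesaki modules}, Trans. Amer. Math. Soc. 368 (2016).

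\bibitem{SzSSA} G.~Szab\'o, \emph{Strongly self-absorbing \cstar-dynamical systems}, Trans. Amer. Math. Soc. 370 (2018); corrigendum, ibid. 373 (2020).

\bibitem{SzKP} G.~Szab\'o, \emph{Equivariant Kirchberg--Phillips-type absorption for amenable group actions}, Comm. Math. Phys. 361 (2018).

\bibitem{SzRD} G.~Szab\'o, \emph{Rokhlin dimension: absorption of model actions}, Anal. PDE 12 (2019).

\bibitem{SzR} G.~Szab\'o, \emph{The classification of Rokhlin flows on \cstar-algebras}, Comm. Math. Phys. 382 (2021).

\bibitem{SzSI} G.~Szab\'o, \emph{Equivariant property (SI) revisited}, Anal. PDE 14 (2021).

\bibitem{TTY} M.~Tsukamoto, M.~Tsutaya, M.~Yoshinaga, \emph{$G$-index, topological dynamics and the marker property}, Israel J. Math. 251 (2022).

\end{thebibliography}
\end{document}
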